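\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb F_q}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\adv}{adv}

\title{Average-Case Hardness of Permanents of Random Matrices over Fixed Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $q$ be a fixed odd prime power, and let $A_n\in\F^{n\times n}$ be uniformly random. Sun, Yang, and Zeng proved that no fixed guess equals $\per(A_n)$ with probability greater than $1/q+o(1)$. We study guesses made by algorithms that see the matrix. The classical average-case hardness theorems for the permanent do not apply, because they require the field to grow with $n$.

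We prove that any algorithm that predicts $\per(A_n)$ with probability $1/q+\eps$, for a fixed $\eps>0$, can be used to compute the permanent of \emph{every} $n\times n$ matrix over $\F$, with overhead
\[
n^{O(1)}q^{25n/(q-2)}.
\]
Consequently, under the randomized exponential time hypothesis, there is $\delta>0$ such that, for all but finitely many odd prime powers $q$, no algorithm running in time $2^{\delta n}$ predicts $\per(A_n)$ with probability $1/q+\eps$ for all large $n$. The threshold $1/q$ is optimal, and the running time is optimal up to the value of $\delta$. For every odd $q$, including $q=3$, we also prove unconditionally that success probability $1/q+\eps$ in polynomial time implies success probability $1-n^{-c}$ in polynomial time for every $c$.
\end{abstract}

\section{Introduction}\label{introduction}
Let $q$ be a power of an odd prime $p$. The permanent of $A=(a_{ij})\in\F^{n\times n}$ is
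\[
\per(A)=\sum_{\sigma\in S_n}\prod_{i=1}^n a_{i,\sigma(i)}.
\]
Ryser's formula computes it in time $2^nn^{O(1)}$, and Valiant's reduction shows that it is as hard as counting satisfying assignments modulo $p$ \cite{Valiant}. Throughout, $A_n$ denotes a uniformly random matrix in $\F^{n\times n}$. One expects $\per(A_n)$ to behave like a random field element in two senses. It should be nearly uniform, and it should be hard to predict from $A_n$.

The first expectation is now a theorem. Ghasemi, Gross, and Kopparty conjectured that $\Pr[\per(A_n)=0]=1/q+o(1)$ \cite{GGK}, and Hunter, Kwan, and Sauermann separated this probability from its analogue for the determinant \cite{HKS}. Sun, Yang, and Zeng proved the conjecture with total-variation error $O((\log n)/n)$ \cite{SYZ}. Khodabandeh and Shinkar then obtained an exponentially small error \cite{KS}.

The second expectation is older. Building on work of Beaver and Feigenbaum \cite{BF}, Lipton restricted the permanent to a random line and showed that, over a large field, an algorithm for almost all matrices gives an algorithm for all matrices \cite{Lipton}. The required success probability was lowered by Gemmell, Lipton, Rubinfeld, Sudan, and Wigderson \cite{GLRSW}, by Gemmell and Sudan \cite{GS}, and by Feige and Lund \cite{FL}. Cai, Pavan, and Sivakumar gave a reduction from any inverse-polynomial success probability \cite{CPS}. In these results on uniform matrices, the field size grows at least polynomially with $n$.

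Over a fixed field, a line has too few points to determine a polynomial of degree $n$. Feigenbaum and Fortnow obtained average-case hardness in this setting for a nonuniform distribution \cite{FF}. For uniform matrices, Ghasemi, Gross, and Kopparty record that $\mathrm{Mod}_p\mathrm P$-hardness is unknown even at success probability $99\%$, and they give this as a motivation for their conjecture \cite[Section~1]{GGK}. To our knowledge, the following broader question has not been answered for any fixed field.

\begin{problem}\label{mainproblem}
Fix a finite field $\F$ of odd characteristic. Does a standard worst-case hypothesis imply that $\per(A_n)$ is hard to compute with probability $99\%$? Does it imply that one cannot do appreciably better than a random guess?
\end{problem}

A \emph{predictor} is a randomized map $\mathcal A$ from square matrices over $\F$ to $\F$. Its \emph{error} at order $n$ is $\Pr[\mathcal A(A_n)\neq\per(A_n)]$, and its \emph{advantage} is
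\[
\adv_n(\mathcal A)=\max_{x\in\F}\Pr[\per(A_n)-\mathcal A(A_n)=x]-\frac1q.
\]
Thus success probability $1/q+\eps$ implies advantage at least $\eps$. Asymptotic uniformity of $\per(A_n)$ says exactly that the constant predictor has advantage $o(1)$. Our main result is a worst-case to average-case reduction from any constant advantage.

\begin{theorem}\label{maintheorem}
Let $q$ be an odd prime power and let $\eps>0$. There are a constant $K=K(q,\eps)$ and a randomized oracle algorithm with running time
\begin{equation}
O\bigl(n^K q^{25n/(q-2)}\bigr)
\label{overhead}
\end{equation}
with the following property. For every $W\in\F^{n\times n}$ and every oracle $\mathcal A$ with $\adv_n(\mathcal A)\geq\eps$, the algorithm outputs $\per(W)$ with probability at least $2/3$.
\end{theorem}

The exponential rate in \eqref{overhead} is independent of $\eps$ and tends to zero as $q$ grows. The randomized exponential time hypothesis (rETH) asserts that, for some $s>0$, no randomized algorithm decides satisfiability of $3$-CNF formulas on $N$ variables in time $O(2^{sN})$ with error at most $1/3$ \cite{IPZ,DHMTW}. Its \emph{almost-everywhere form} asserts that each algorithm with this running time fails for all sufficiently large $N$.

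\begin{corollary}\label{hardnesscorollary}
Assume rETH. There are constants $\delta>0$ and $q_0$ such that, for every odd prime power $q\geq q_0$ and every randomized algorithm $\mathcal A$ with running time $O(2^{\delta n})$, one has
\[
\liminf_{n\to\infty}\adv_n(\mathcal A)=0.
\]
Under the almost-everywhere form of rETH, the constants may be chosen so that
\begin{equation}
\lim_{n\to\infty}\Pr[\per(A_n)-\mathcal A(A_n)=x]=\frac1q
\qquad\text{for every }x\in\F.
\label{pseudorandom}
\end{equation}
\end{corollary}

This answers both parts of Problem~\ref{mainproblem} for all but finitely many fields of odd order. The result has two limitations. The reduction takes exponential time, so it does not give $\mathrm{Mod}_p\mathrm P$-hardness under polynomial-time reductions. Moreover, $q_0$ depends on the constant in rETH, and for $q<193$ the bound \eqref{overhead} exceeds the cost of Ryser's formula. In particular, we do not prove hardness over $\mathbb F_3$. We do show that the two parts of Problem~\ref{mainproblem} are equivalent for polynomial-time algorithms over every field of odd order.

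\begin{theorem}\label{amplificationtheorem}
Let $q$ be an odd prime power and let $\eps>0$. Suppose that a randomized polynomial-time algorithm has advantage at least $\eps$ for all large $n$. Then, for every $c>0$, some randomized polynomial-time algorithm computes $\per(A_n)$ with probability at least $1-n^{-c}$ for all large $n$.
\end{theorem}

A blockwise version of Lipton's interpolation writes any permanent, up to sign, as a sum of about $q^{n/(q-2)}$ permanents of uniform matrices. This is useful only for predictors with exponentially small error. The main task is therefore to pass from advantage $\eps$ to error $\eta$ at cost $n^{O(1)}\eta^{-C}$, with $C$ independent of $q$.

We do this in three steps. First, the theorem of Sun, Yang, and Zeng shows that distinct linear combinations of $j\times j$ permanents are almost uncorrelated. A weak predictor therefore gives a bounded list of candidates for the permanent as a function of its last $j$ rows, and the list contains the right one with constant probability. Second, we make this probability close to one without letting the list grow indefinitely. The identity $y^p=0$ for linear forms in the square-zero algebra places the restriction of the permanent to a family of rank-$r$ perturbations in a space of dimension at most $p^{2r}$. We show that this space is a code whose distance does not deteriorate with $r$. Third, we guess the correct candidate at one random location and carry this choice to the input, one row at a time.

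Several ingredients follow familiar patterns. The first step uses the Johnson bound and a prefix search in the manner of Goldreich and Levin \cite{GL}. Low-rank perturbations and samplers have been used to amplify algorithms for problems in linear algebra \cite{AGGS,HS,CMS}. Selecting from a list by means of a trusted value is standard in local list decoding \cite{STV}, and propagating that value through overlapping local views appears in \cite{DHIP}.

\medskip
Section~\ref{algebraicsection} sets up the local function spaces and proves the vanishing estimates. Section~\ref{listsection} constructs the lists and reduces their failure probability. Section~\ref{propagationsection} converts the lists into predictors. Section~\ref{completionsection} proves the three results above.

\section{Algebraic encoding and vanishing estimates}\label{algebraicsection}
We write $(B;Y)$ for the matrix obtained by placing $B$ above $Y$, and $Y_S$ for the submatrix of $Y$ with column set $S$. Fix a nontrivial additive character $\psi$ of $\F$ and set $\gamma_j=|\E\,\psi(\per A_j)|$. By \cite[Corollary~1.3]{SYZ}, the law of $\per(A_j)$ is within $O((\log j)/j)$ of uniform in total variation. Hence
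\begin{equation}
\lim_{j\to\infty}\gamma_j=0.
\label{uniformity}
\end{equation}

A function on $\F^{j\times b}$ is \emph{row-affine} if it is affine in each row separately. It then has a unique expansion in monomials containing at most one entry from each row. Its \emph{leading part} is the sum of the terms of degree $j$. The argument for the next lemma is standard in the theory of analytic rank \cite{Lovett}.

\begin{lemma}\label{biaslemma}
Let $f$ be row-affine on $\F^{j\times b}$ with leading part $\sum_{|S|=j}c_S\per(Y_S)$, where some $c_S$ is nonzero. Then $|\E_Y\psi(f(Y))|\leq\gamma_j$.
\end{lemma}

\begin{proof}
Choose $S$ with $c_S\neq0$ and fix all columns outside $S$. What remains is a row-affine function $g$ on $\F^{j\times j}$ with leading part $c_S\per$. Write $g=g_1+g_0$, where $g_1$ is linear in the first row and $g_0$ does not involve that row. The average of $\psi(g_1)$ over the first row is $0$ or $1$, so $|\E\psi(g)|\leq\E\psi(g_1)$. Repeating this for the other rows gives $|\E\psi(g)|\leq\E\psi(c_S\per A_j)$. The right side equals $\gamma_j$, as one sees by rescaling a row. Averaging over the fixed columns proves the lemma.
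\end{proof}

We use the two graded algebras
\[
R_n=\F[x_1,\ldots,x_n]/(x_1^2,\ldots,x_n^2),
\qquad
\Lambda_r=\F[z_1,\ldots,z_r]/(z_1^p,\ldots,z_r^p),
\]
and identify row vectors with linear forms. As in \cite[Lemma~2.1]{SYZ}, the product in $R_n$ of the rows of an $n\times n$ matrix $A$ is $\per(A)x_1\cdots x_n$. In both algebras, the $p$th power of every linear form is zero. Thus each $V\in\F^{r\times n}$ defines a homomorphism $\varphi_V\colon\Lambda_r\to R_n$ sending $y\in\F^r$ to $yV$.

Let $\mathcal H_{j,r}$ be the space of functions $Z\mapsto\lambda(Z_1\cdots Z_j)$ on $\F^{j\times r}$, where $Z_1,\ldots,Z_j$ are the rows of $Z$ and $\lambda$ is a linear functional on $(\Lambda_r)_j$. Products of $j$ linear forms span $(\Lambda_r)_j$, so the function determines $\lambda$. Let $\mathcal C_{j,r}$ be the space of functions on $\F^{r\times r}\times\F^{j\times r}$ of the form
\begin{equation}
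f(X,Z)=\sum_{\alpha\in\{0,\ldots,p-1\}^r}
\lambda_\alpha\bigl(X_1^{\alpha_1}\cdots X_r^{\alpha_r}Z_1\cdots Z_j\bigr),
\label{code}
\end{equation}
where $\lambda_\alpha$ is a linear functional on $(\Lambda_r)_{|\alpha|+j}$. Clearly $\dim\mathcal H_{j,r}\leq p^r$ and $\dim\mathcal C_{j,r}\leq p^{2r}$.

\begin{lemma}\label{encodinglemma}
Let $B\in\F^{(n-j)\times n}$, $U\in\F^{(n-j)\times r}$, and $V\in\F^{r\times n}$. Then $(X,Z)\mapsto\per(B+UXV;ZV)$ belongs to $\mathcal C_{j,r}$, and the function
\[
T_{B,V}(Z)=\per(B;ZV)
\]
belongs to $\mathcal H_{j,r}$.
\end{lemma}

\begin{proof}
The $i$th row of $B+UXV$ is $B_i+\sum_aU_{ia}\varphi_V(X_a)$. Since $X_a^p=0$, the product of these rows is $\sum_\alpha G_\alpha\varphi_V(X_1^{\alpha_1}\cdots X_r^{\alpha_r})$, where $\alpha$ ranges as in \eqref{code} and $G_\alpha\in R_n$ depends only on $B$ and $U$. Let $\lambda_\alpha(g)$ be the coefficient of $x_1\cdots x_n$ in $G_\alpha\varphi_V(g)$. This gives \eqref{code}. The second assertion is the case $X=0$.
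\end{proof}

For $d\geq0$, set $\theta_d=(2/3)^{\lfloor d/p^2\rfloor}$. The next proof uses the footprint bound \cite{GH}, whose short argument we include.

\begin{lemma}\label{steplemma}
Let $1\leq a\leq p-1$. For $0\leq e\leq a$, let $\mu_e$ be a linear functional on $(\Lambda_r)_{d+e}$, and suppose that $\mu_a\neq0$. If $y\in(\Lambda_r)_1$ is uniform, then the functional $g\mapsto\sum_{e=0}^a\mu_e(y^eg)$ on $(\Lambda_r)_d$ is zero with probability at most $\theta_d$.
\end{lemma}

\begin{proof}
Let $z^\beta$ be the lexicographically largest monomial with $\mu_a(z^\beta)\neq0$. It involves at least $d/p$ variables. Its support therefore contains $m=\lfloor d/p^2\rfloor$ disjoint sets $I_1,\ldots,I_m$ of size $a$.

Write $y=\sum_it_iz_i$. For one of these sets $I$, let $g_I=z^\beta/\prod_{i\in I}z_i$ and $F_I(t)=\sum_e\mu_e(y^eg_I)$. This polynomial has degree at most $a$. For $|\kappa|=a$, its coefficient of $t^\kappa$ is $(a!/\kappa!)\mu_a(z^\kappa g_I)$. By the choice of $\beta$, this coefficient vanishes when $t^\kappa$ is lexicographically larger than $t_I=\prod_{i\in I}t_i$. The coefficient of $t_I$ is $a!\mu_a(z^\beta)$, which is nonzero because $a<p$. Hence $t_I$ is the leading monomial of $F_I$ in graded lexicographic order.

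Let $\Omega\subseteq\F^r$ be the common zero set of $F_{I_1},\ldots,F_{I_m}$. Division by these polynomials and by the polynomials $t_i^q-t_i$ shows that every function on $\Omega$ is a combination of monomials that have all exponents below $q$ and are divisible by none of $t_{I_1},\ldots,t_{I_m}$. Counting these monomials gives
\[
|\Omega|\leq q^r\bigl(1-(1-1/q)^a\bigr)^m\leq q^r(2/3)^m,
\]
since $(1-1/q)^{q-1}>1/3$. The functional in the statement can vanish only when $t\in\Omega$.
\end{proof}

For a matrix $Z$ with $jk$ rows, let $Z^{(1)},\ldots,Z^{(k)}$ be its consecutive blocks of $j$ rows. For $f\in\mathcal C_{j,r}$, write
\[
f[X,Z]=\bigl(f(X,Z^{(1)}),\ldots,f(X,Z^{(k)})\bigr)\in\F^k.
\]
The essential feature of the following estimate is that it does not depend on $r$.

\begin{lemma}\label{distancelemma}
Let $f\in\mathcal C_{j,r}$ be nonzero, and let $X\in\F^{r\times r}$ and $Z\in\F^{jk\times r}$ be independent and uniform. Then
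\begin{equation}
\Pr\bigl[f[X,Z]=0\bigr]\leq\sum_{d\geq j}\theta_d+(1-2^{-j})^k.
\label{distance}
\end{equation}
\end{lemma}

\begin{proof}
Among the indices with $\lambda_\alpha\neq0$ in \eqref{code}, choose $\alpha$ to maximize $\alpha_r$, then $\alpha_{r-1}$, and so on. For $0\leq i\leq r$, let $d_i=j+\alpha_{i+1}+\cdots+\alpha_r$ and define a functional on $(\Lambda_r)_{d_i}$ by
\[
\nu_i(g)=\sum_{\beta:\ \beta_l=\alpha_l\text{ for all }l>i}
\lambda_\beta\bigl(X_1^{\beta_1}\cdots X_i^{\beta_i}g\bigr).
\]
Then $\nu_0=\lambda_\alpha\neq0$, and $f(X,\cdot)$ is the member of $\mathcal H_{j,r}$ defined by $\nu_r$.

By the choice of $\alpha$, only terms with $\beta_i\leq\alpha_i$ contribute to $\nu_i$. Grouping them by $e=\beta_i$ gives $\nu_i(g)=\sum_{e=0}^{\alpha_i}\mu_e(X_i^eg)$, where each $\mu_e$ depends only on $X_1,\ldots,X_{i-1}$ and $\mu_{\alpha_i}=\nu_{i-1}$. If $\alpha_i=0$, then $\nu_i=\nu_{i-1}$. Otherwise Lemma~\ref{steplemma} gives $\Pr[\nu_{i-1}\neq0,\ \nu_i=0]\leq\theta_{d_i}$. The integers $d_i$ with $\alpha_i>0$ are distinct and at least $j$. Therefore $\Pr[\nu_r=0]\leq\sum_{d\geq j}\theta_d$.

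If $\nu_r\neq0$, then $f(X,\cdot)$ is a nonzero $j$-linear form. It is nonzero at a uniform argument with probability at least $(1-1/q)^j\geq2^{-j}$. Independence of the $k$ blocks of $Z$ now gives \eqref{distance}.
\end{proof}

\section{Bounded lists and error reduction}\label{listsection}
Fix $q$ and $0<\eps<1$. In this section and the next, implicit constants and the degrees of polynomial time bounds may depend on $q$ and $\eps$, and $n$ is sufficiently large in terms of them. An oracle call has unit cost and uses fresh randomness. Algorithms may draw uniform elements from finite ranges, which fair coins simulate with negligible error and polynomial overhead.

Set
\[
L_0=\lceil256/\eps^3\rceil,\qquad
L=\lceil8(L_0+1)/\eps\rceil,\qquad
\tau=\tfrac14q^{-L-1}.
\]
Using \eqref{uniformity}, choose $j$ and then $k$ so that $\gamma_j\leq\eps^2/32$ and the right side of \eqref{distance} is at most $\tau$. These constants remain fixed from now on.

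An \emph{instance} is a pair $\omega=(B,Y)$ with $B\in\F^{(n-j)\times n}$ and $Y\in\F^{jk\times n}$. Its \emph{value} is
\[
v(\omega)=\bigl(\per(B;Y^{(1)}),\ldots,\per(B;Y^{(k)})\bigr)\in\F^k.
\]
An \emph{$(\ell,\eta)$-list procedure} is a randomized procedure that returns at most $\ell$ vectors on every instance and, for uniform $\omega$, omits $v(\omega)$ with probability at most $\eta$.

\begin{lemma}\label{initiallemma}
Given an oracle $\mathcal A$ with $\adv_n(\mathcal A)\geq\eps$, there is a polynomial-time $(L_0,1-\eps/4)$-list procedure.
\end{lemma}

\begin{proof}
For $D\in\F^{j\times n}$, Laplace expansion gives $\per(B;D)=\sum_{|S|=j}c_S\per(D_S)$, where the vector $c=(c_S)$ depends only on $B$. It suffices to list candidates for $c$, since $c$ determines $v(B,Y)$ in polynomial time.

Let $b=j(L_0+1)^2$ and let $I\subseteq[n]$ have size $b$. A \emph{trial} on $I$ chooses the columns of $D$ outside $I$ uniformly and queries $\mathcal A(B;D)$ for every choice of $D_I$. This produces a table $g$ of constant size. Consider all row-affine functions of $D_I$ that agree with $g$ on at least a $1/q+\eps/4$ fraction of the table and have a leading part of the form $\sum_{S\subseteq I}c'_S\per(D_S)$. The trial finds them by exhaustive search and reports their vectors $c'$.

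We claim that at most $32/\eps^2$ vectors are reported. Take such functions $f_1,\ldots,f_M$ with distinct leading parts. Regard $G=\psi(tg(D_I))$ and $F_i=\psi(tf_i(D_I))$ as unit vectors in $L^2$ of the uniform pair $(D_I,t)$, where $t\in\F^\times$. Agreement on a fraction $a$ gives inner product $(qa-1)/(q-1)$, so $\langle G,F_i\rangle\geq\eps/4$. Lemma~\ref{biaslemma} gives $|\langle F_i,F_l\rangle|\leq\gamma_j$ for $i\neq l$. Hence
\[
\frac{M^2\eps^2}{16}\leq\Bigl\|\sum_iF_i\Bigr\|^2\leq M+\frac{M^2\eps^2}{32},
\]
which proves the claim.

For each $I$, run $n$ independent trials, and let $\mathcal L_I$ consist of the vectors reported at least $\eps n/8$ times. Then $|\mathcal L_I|\leq L_0$. Order the $j$-subsets of $[n]$. Call an assignment of values to an initial segment \emph{admissible} if, for every $I$, some member of $\mathcal L_I$ agrees with it on all assigned subsets of $I$.

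Each segment has at most $L_0$ admissible assignments. Indeed, given $L_0+1$ of them, choose for each pair a subset on which they differ. All the chosen subsets lie in one set $I$ of size $b$, and this forces $|\mathcal L_I|>L_0$. We can therefore find all complete admissible assignments in polynomial time by extending one coordinate at a time. These are our candidates for $c$.

Let $x$ attain the maximum in the definition of $\adv_n(\mathcal A)$. For at least an $\eps/2$ fraction of the matrices $B$, one has
\[
\Pr_D[\mathcal A(B;D)=\per(B;D)-x]\geq\frac1q+\frac\eps2.
\]
Fix such a $B$. In a trial on $I$, the function $D_I\mapsto\per(B;D)-x$ is row-affine with leading part $\sum_{S\subseteq I}c_S\per(D_S)$. It has the required agreement with probability at least $\eps/4$. By Hoeffding's inequality and a union bound, $c$ is admissible except with probability $n^be^{-\eps^2n/32}\leq1/2$. The overall success probability is at least $\eps/4$.
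\end{proof}

We next fix a set of test points for $\mathcal C_{j,r}$. Recall that $h$ independent uniform vectors in $\F^r$ are linearly dependent with probability at most $q^{h-r}$.

\begin{lemma}\label{designlemma}
For every sufficiently large even $r$, there are $N=q^{3r}$ pairs $(P_s,Q_s)\in\F^{r\times r}\times\F^{jk\times r}$, with every $Q_s$ of rank $jk$, such that the following hold.
\begin{enumerate}[(i)]
\item Every nonzero $f\in\mathcal C_{j,r}$ has $f[P_s,Q_s]=0$ for at most $3\tau N$ indices $s$.
\item For all but at most $q^{-r/4}N^2$ ordered pairs $(s,t)$, the rows of $Q_s$, the rows of $Q_t$, and the first $r/2$ rows of $P_t-P_s$ are jointly linearly independent.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the pairs independently and uniformly subject to the rank condition. That condition has probability at least $1/2$, so Lemma~\ref{distancelemma} gives $\Pr[f[P_s,Q_s]=0]\leq2\tau$ for each nonzero $f$. By Hoeffding's inequality, (i) fails with probability at most $q^{p^{2r}}e^{-2\tau^2N}$. The expected fraction of exceptional pairs in (ii) is at most $1/N+4q^{2jk-r/2}$. Together with Markov's inequality, these bounds show that both failure probabilities tend to zero as $r\to\infty$.
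\end{proof}

Fix such an $r$, large enough that $\eta_0=q^{-r/6}$ satisfies
\begin{equation}
\frac{128}{\eps^2}q^{-r/4}\leq\eta_0
\qquad\text{and}\qquad
12(L+1)^2\eta_0\leq q^{-r/8}.
\label{rchoice}
\end{equation}
The test points and the space $\mathcal C_{j,r}$ have constant size, and we build them into the algorithm.

\begin{lemma}\label{reductionlemma}
Each of the following conversions uses $N$ calls to the given procedure and polynomial additional time.
\begin{enumerate}[(a)]
\item An $(L_0,1-\eps/4)$-list procedure gives an $(L,\eta_0)$-list procedure.
\item If $\ell\leq L$ and $\eta\leq\eta_0$, an $(\ell,\eta)$-list procedure gives an $(\ell,q^{-r/8}\eta)$-list procedure.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho=\eps/8$ in case (a) and $\rho=1-1/(2L+2)$ in case (b). On input $\omega=(B,Y)$, choose $U\in\F^{(n-j)\times r}$ uniformly, and extend $Y$ to $V\in\F^{r\times n}$ by appending uniform rows. Call the given procedure on the instances
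\[
\omega_s=(B_s,Y_s)=(B+UP_sV,\ Q_sV),\qquad1\leq s\leq N.
\]
Retain every $f\in\mathcal C_{j,r}$ for which $f[P_s,Q_s]$ lies in the $s$th list for at least $\rho N$ indices $s$. For each retained $f$, output $f[0,Q_0]$, where $Q_0$ consists of the first $jk$ rows of the $r\times r$ identity matrix.

We first bound the output size. Suppose that the input lists have size at most $\ell$, and consider $M\leq L+1$ retained functions. At each index $s$, the number of them whose value lies in the list is at most $\ell$ plus the number of pairs with equal values. Averaging over $s$ and using Lemma~\ref{designlemma}(i) gives
\[
M\rho\leq\ell+3\tau\binom M2<\ell+\frac12,
\]
because $(L+1)^2\leq q^{L+1}$. In case (a), where $\ell=L_0$, this excludes $M=L$. In case (b), it excludes $M=\ell+1$. Both size bounds follow.

By Lemma~\ref{encodinglemma}, the function $f^*(X,Z)=\per(B+UXV;ZV)$ lies in $\mathcal C_{j,r}$. It satisfies $f^*[P_s,Q_s]=v(\omega_s)$ and $f^*[0,Q_0]=v(\omega)$. Thus the new procedure succeeds whenever the fraction $\Phi$ of failed calls is at most $1-\rho$.

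\begin{claim}\label{varianceclaim}
If $\omega$ is uniform and the given procedure has failure probability exactly $\eta'$, then $\E\Phi=\eta'$ and $\operatorname{Var}\Phi\leq2q^{-r/4}\eta'$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{varianceclaim}]
The matrices $B$, $U$, and $V$ are independent and uniform. Hence $B_s$ is uniform and independent of $(U,V)$. Since $Q_s$ has full row rank, $\omega_s$ is uniform, and $\E\Phi=\eta'$.

Let $e_Y(B)\in[0,1]$ be the failure probability on the instance $(B,Y)$. Take a nonexceptional pair $(s,t)$ in Lemma~\ref{designlemma}(ii), and put $H=(P_t-P_s)V$, so that $B_t=B_s+UH$. The matrices $Y_s$ and $Y_t$ and the first $r/2$ rows of $H$ are independent and uniform. For every nonzero $\Xi\in\F^{(n-j)\times n}$, averaging first over $U$ gives
\[
\E\bigl[\psi(\langle\Xi,UH\rangle)\mid Y_s,Y_t\bigr]
=\Pr\bigl[\Xi H^{\mathsf T}=0\mid Y_s,Y_t\bigr]\leq q^{-r/2},
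\]
where $\langle\cdot,\cdot\rangle$ is the entrywise pairing. Fourier expansion in $B_s$, followed by the Cauchy--Schwarz inequality and Parseval's identity, therefore yields
\[
\E\bigl[e_{Y_s}(B_s)e_{Y_t}(B_t)\mid Y_s,Y_t\bigr]
\leq\|e_{Y_s}\|_1\|e_{Y_t}\|_1+q^{-r/2}\|e_{Y_s}\|_2\|e_{Y_t}\|_2.
\]
Here the norms refer to the uniform probability measure. We have $\E_Y\|e_Y\|_1=\eta'$ and $(\E_Y\|e_Y\|_2)^2\leq\eta'$. Consequently, calls $s$ and $t$ both fail with probability at most $(\eta')^2+q^{-r/2}\eta'$. For an exceptional pair, including $s=t$, this probability is at most $\eta'$. Averaging over all pairs proves the claim.
\end{proof}

In case (a), Chebyshev's inequality and \eqref{rchoice} give
\[
\Pr[\Phi>1-\eps/8]\leq\frac{2q^{-r/4}}{(\eps/8)^2}\leq\eta_0.
\]
In case (b), Markov's inequality for $\Phi^2$ gives
\[
\Pr\Bigl[\Phi>\frac1{2L+2}\Bigr]
\leq4(L+1)^2\bigl(\eta+2q^{-r/4}\bigr)\eta
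\leq12(L+1)^2\eta_0\eta\leq q^{-r/8}\eta.\qedhere
\]
\end{proof}

\begin{proposition}[Iterated error reduction]\label{iterationproposition}
Let $0<\eta<1$. There are oracle procedures with running time $n^{O(1)}\eta^{-24}$ that implement
\begin{enumerate}[(a)]
\item an $(L,\eta)$-list procedure, given a predictor with advantage at least $\eps$;
\item a predictor with error at most $\eta$, given a predictor with error at most $\eta_0/k$.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (a), Lemmas~\ref{initiallemma} and~\ref{reductionlemma}(a) give an $(L,\eta_0)$-list procedure. In case (b), calling the predictor $k$ times gives a $(1,\eta_0)$-list procedure. Let $t$ be the least integer with $q^{-tr/8}\leq\eta$, and apply Lemma~\ref{reductionlemma}(b) $t$ times. The number of calls to the starting procedure is
\[
N^t=(q^{tr/8})^{24}\leq N\eta^{-24}.
\]
Finally, a $(1,\eta)$-list procedure gives a predictor with error at most $\eta$. One writes the input as $(B;Y^{(1)})$, chooses the other blocks of $Y$ uniformly, and returns the first coordinate of the listed vector, or $0$ if the list is empty.
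\end{proof}

\section{Candidate subspaces and propagation}\label{propagationsection}
We must now choose from the lists consistently across different inputs. To make the probability of an ambiguous choice polynomially small, we work with logarithmically many free rows. Choose $J=\lceil K_0\log n\rceil$, where the constant $K_0$ is large enough that
\begin{equation}
2q^L\bigl(\theta_J+e^{-2J/3}\bigr)\leq n^{-3}.
\label{Jchoice}
\end{equation}
Put $u=3J$ and $h=u+2$. The algebra $\Lambda_h$ has dimension $p^h=n^{O(1)}$. We store a member of $\mathcal H_{J+1,h}$ or $\mathcal H_{J,u}$ by the values of its functional on monomials. Evaluation, linear substitution, and linear algebra in these spaces then take polynomial time. Throughout this section, we have an oracle $\mathcal A$ with $\adv_n(\mathcal A)\geq\eps$.

\begin{lemma}\label{subspacelemma}
There is a polynomial-time procedure that, given $C\in\F^{(n-J-1)\times n}$ and $V\in\F^{h\times n}$, returns a subspace $E\subseteq\mathcal H_{J+1,h}$ of dimension at most $L$. For uniform $(C,V)$, one has $\Pr[T_{C,V}\notin E]\leq n^{-3}$.
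\end{lemma}

\begin{proof}
Let $M=np^h$. Independently choose $M$ pairs $(P,Q)\in\F^{(J+1-j)\times h}\times\F^{jk\times h}$, each uniform subject to $(P;Q)$ having full row rank. For $T\in\mathcal H_{J+1,h}$, write
\[
T[P,Q]=\bigl(T(P;Q^{(1)}),\ldots,T(P;Q^{(k)})\bigr).
\]
For uniform $(C,V)$, the instance $((C;PV),QV)$ is uniform, and its value is $T_{C,V}[P,Q]$. Apply to each such instance the list procedure of Proposition~\ref{iterationproposition}(a) with $\eta=1/(2Mn^3)$.

Let $E'$ be the space of all $T$ such that, for every sampled pair, $T[P,Q]$ lies in the linear span of the corresponding list. It can be computed by Gaussian elimination, and it contains $T_{C,V}$ except with probability $n^{-3}/2$. Return $E=E'$ if $\dim E'\leq L$, and return $E=\{0\}$ otherwise.

For nonzero $T$, the function $(X,Z)\mapsto T(X_1;\ldots;X_{J+1-j};Z)$ is a nonzero member of $\mathcal C_{j,h}$. The rank condition has probability at least $1/2$, so Lemma~\ref{distancelemma} gives $\Pr[T[P,Q]=0]\leq2\tau$. Hence, except with probability $q^{p^h}e^{-2\tau^2M}\leq n^{-3}/2$, every nonzero $T$ vanishes at no more than $3\tau M$ sampled pairs.

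On this event, $\dim E'\leq L$. Otherwise, take a subspace of $E'$ of dimension $L+1$. At each sampled pair, evaluation maps it into a space of dimension at most $L$, so some nonzero member vanishes. One nonzero member then vanishes at $q^{-L-1}M=4\tau M$ or more pairs, which is a contradiction.
\end{proof}

\begin{proposition}\label{propagationproposition}
A polynomial-time preprocessing procedure outputs descriptions of at most $q^L$ predictors, each running in polynomial time with oracle $\mathcal A$. With probability at least $1-3/n$, one of them has error at most $1/n$.
\end{proposition}

\begin{proof}
Let $m=n-J$. The preprocessing chooses a \emph{seed} of $u+m$ independent uniform rows $w_1,\ldots,w_{u+m}\in\F^n$. Given an input $A$, append its $n$ rows to this sequence. For $0\leq i\leq n$, set
\[
V_i=(w_{i+1};\ldots;w_{i+u}),\qquad
B_i=(w_{i+u+1};\ldots;w_{i+u+m}),\qquad
T_i=T_{B_i,V_i}\in\mathcal H_{J,u}.
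\]
The function $T_0$ depends only on the seed. The matrix $A$ consists of the last $J$ rows of $V_n$ followed by $B_n$, so $\per(A)$ is a value of $T_n$.

We describe a step that computes $T_{i+1}$ from $T_i$. Let $C$ consist of the $m-1$ rows shared by $B_i$ and $B_{i+1}$, and let
\[
V^+=(w_{i+1};\ldots;w_{i+u+1};w_{i+u+m+1})\in\F^{h\times n}.
\]
Choose a uniform invertible $h\times h$ matrix $G$ with rows $g_1,\ldots,g_h$, and put $V=G^{-1}V^+$. Define linear maps $\pi,\pi'\colon\mathcal H_{J+1,h}\to\mathcal H_{J,u}$ by
\[
(\pi T)(Z)=T\bigl(g_{u+1};Z(g_1;\ldots;g_u)\bigr),
\qquad
(\pi'T)(Z)=T\bigl(g_{u+2};Z(g_2;\ldots;g_{u+1})\bigr).
\]
The $l$th row of $V^+$ is $g_lV$, and the permanent is symmetric in its rows. Therefore
\begin{equation}
\pi T_{C,V}=T_i\qquad\text{and}\qquad\pi'T_{C,V}=T_{i+1}.
\label{overlap}
\end{equation}
Compute the subspace $E$ of Lemma~\ref{subspacelemma} for $(C,V)$. Find $T\in E$ whose image under $\pi$ is the current function, and replace the current function by $\pi'T$. If there is no such $T$, replace it by zero. By \eqref{overlap}, this step takes $T_i$ to $T_{i+1}$ whenever $T_{C,V}\in E$ and $\pi$ is injective on $E$.

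\begin{claim}\label{injectiveclaim}
If the seed and the input are independent and uniform, then these two conditions hold with probability at least $1-2n^{-3}$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{injectiveclaim}]
The pair $(C,V)$ is uniform and independent of $G$. Thus $T_{C,V}\in E$ except with probability $n^{-3}$, and $E$ is independent of $G$. Condition on $E$ and fix a nonzero $T\in E$.

Suppose first that $g_1,\ldots,g_h$ are independent and uniform. By Lemma~\ref{steplemma} with $a=1$, the $J$-linear form $T(g_{u+1};\cdot)$ is nonzero except with probability $\theta_J$. If it is nonzero, examine $g_1,\ldots,g_u$ in order. Substitute each vector into the first unfilled argument if doing so leaves a nonzero form, and discard it otherwise. As long as an argument remains, each attempt succeeds with conditional probability at least $1-1/q\geq2/3$. Since $u=3J$, Hoeffding's inequality shows that all $J$ arguments are filled except with probability $e^{-2J/3}$. When they are filled, $\pi T\neq0$.

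A uniform square matrix over $\F$ is invertible with probability at least $1-\sum_{l\geq1}q^{-l}\geq1/2$. For the actual choice of $G$, we thus have $\Pr[\pi T=0]\leq2(\theta_J+e^{-2J/3})$. A union bound over the nonzero members of $E$ and \eqref{Jchoice} complete the proof.
\end{proof}

Each guess for $T_0$ defines a predictor, which performs the $n$ steps and evaluates the final function. For the correct guess, its error averaged over the seed is at most $2n^{-2}$. By Markov's inequality, its error is at most $1/n$ for all but a $2/n$ fraction of seeds.

To list the guesses, the preprocessing appends one auxiliary uniform row to the seed and computes $E$ and $\pi$ as in the step $i=0$. The space $\pi(E)$ has at most $q^L$ elements and contains $T_0$ except with probability $n^{-3}$. Output one predictor for each of its elements.
\end{proof}

\section{Interpolation and completion of the proofs}\label{completionsection}
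We first record the blockwise form of Lipton's interpolation.

\begin{lemma}\label{interpolationlemma}
Partition $[n]$ into $b=\lceil n/(q-2)\rceil$ blocks of size at most $q-2$. For $t\in\F^b$, let $D_t$ be the diagonal matrix with entry $t_i$ throughout the $i$th block. Then, for all $W,R\in\F^{n\times n}$,
\begin{equation}
\per(W)=(-1)^b\sum_{t\in(\F^\times)^b}\per(W+D_tR).
\label{interpolation}
\end{equation}
If $R$ is uniform, then each matrix on the right is uniform.
\end{lemma}

\begin{proof}
The polynomial $t\mapsto\per(W+D_tR)$ has constant term $\per(W)$ and degree at most $q-2$ in each variable. The sum $\sum_{x\in\F^\times}x^e$ is $-1$ for $e=0$ and is $0$ for $1\leq e\leq q-2$. This proves \eqref{interpolation}. The last assertion holds because each $D_t$ in the sum is invertible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{maintheorem}]
We may assume that $\eps<1$ and that $n$ is large, since bounded orders can be handled directly. Let $M=(q-1)^b\leq q^{1+n/(q-2)}$ be the number of terms in \eqref{interpolation}. Run Proposition~\ref{propagationproposition}. With probability at least $1-3/n$, one of the resulting predictors has error at most $1/n\leq\eta_0/k$. Call it \emph{good}.

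Apply Proposition~\ref{iterationproposition}(b) to every predictor with $\eta=1/(4M)$, and use the result to evaluate \eqref{interpolation} with a uniform $R$. For the good predictor, this gives $\per(W)$ with probability at least $3/4$ for every $W$. Taking the most frequent answer in $n$ independent runs lowers the error to $e^{-n/8}$. Smaller matrices are handled by adjoining an identity block. We now have at most $q^L$ candidate algorithms, each with running time $n^{O(1)}M^{25}$, and the good one has error at most $e^{-n/8}$ on every matrix of order at most $n$.

We select the answer by downward self-reduction, following the idea of \cite{LFKN}. Query all candidates on $W$. If the surviving candidates agree, output their common answer. Otherwise, choose two that disagree and query them on the minors in the expansion along the first row. Discard a candidate whose answers violate this expansion. If neither does, they disagree on one of the minors, and we continue with that minor. At order one, we can discard an incorrect candidate by inspection.

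Each such descent uses $O(n^2)$ queries and discards a candidate that gave a wrong answer. There are fewer than $q^L$ descents. With probability $1-O(n^2e^{-n/8})$, the good candidate answers all its queries correctly and survives, so the output is $\per(W)$. The total running time is $n^{O(1)}M^{25}$, which gives \eqref{overhead}.
\end{proof}

For the corollary, we need a worst-case reduction whose constants do not depend on the field. It follows from three published results.

\begin{lemma}\label{satlemma}
For every $\xi>0$, there are an integer $c\geq1$ and a randomized algorithm with running time $O(2^{\xi N})$ that maps a $3$-CNF formula on $N$ variables to a list of integer matrices of order $cN$. If the formula is unsatisfiable, all their permanents are zero. If it is satisfiable, then with probability at least $9/10$ one of the permanents is $\pm2^a$ for an integer $a\geq0$.
\end{lemma}

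\begin{proof}
Let $\xi'=\xi/3$. The isolation lemma of Calabro, Impagliazzo, Kabanets, and Paturi \cite{CIKP} gives a width $w=w(\xi')$ and a randomized polynomial-time map to $w$-CNF formulas on the same variables. The map creates no new solutions. On a satisfiable input, it leaves exactly one solution with probability at least $2^{-\xi'N}/N^{O(1)}$. Run it $2^{\xi'N}N^{O(1)}$ times.

The sparsification lemma \cite{IPZ} writes each resulting formula, in time $2^{\xi'N}N^{O(1)}$, as a disjunction of at most $2^{\xi'N}$ $w$-CNF formulas with $O(N)$ clauses each. Introducing variables for partial disjunctions converts these to $3$-CNF formulas of size $O(N)$ with the same numbers of solutions.

Valiant's reduction \cite{Valiant}, whose linear size is used in \cite[Section~3]{DHMTW}, maps a $3$-CNF formula to an integer matrix of order linear in its size. The permanent of this matrix is the number of solutions times a power of two, up to sign. Padding with identity blocks gives a common order $cN$.
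\end{proof}

\begin{proof}[Proof of Corollary~\ref{hardnesscorollary}]
Let $s$ be the constant in the assumed form of rETH, and take $c$ from Lemma~\ref{satlemma} with $\xi=s/4$. Set $\delta=s/(4c)$, and choose $q_0$ so that $25\log_2q\leq\delta(q-2)$ for all $q\geq q_0$.

Let $q\geq q_0$ be odd, and suppose that $\mathcal A$ runs in time $O(2^{\delta n})$ and has advantage at least $\eps>0$ for all large $n$. By Theorem~\ref{maintheorem} and repetition, every permanent of order $n$ over $\F$ can be computed in time $2^{2\delta n}n^{O(1)}$ with error at most $2^{-n^2}$. Apply this to the matrices of Lemma~\ref{satlemma}, reduced modulo $p$, and accept if some permanent is nonzero. Since $p$ is odd, this decides satisfiability with error less than $1/3$ for large $N$. The running time is $2^{3sN/4}N^{O(1)}$, contradicting rETH.

Suppose instead that the advantage is at least $\eps$ for infinitely many $n$. Then there is a fixed $a\in\{0,\ldots,c-1\}$ such that this holds for infinitely many orders $n=cN+a$. Padding to these orders gives an algorithm with the same time bound that is correct for infinitely many $N$. The almost-everywhere form of rETH therefore implies $\adv_n(\mathcal A)\to0$. The $q$ probabilities in \eqref{pseudorandom} sum to one and are each at most $1/q+o(1)$, so each tends to $1/q$.
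\end{proof}

It remains to select a good predictor in polynomial time. We use induction on the order, as in the bootstrapping argument of Impagliazzo and Wigderson \cite{IW}.

\begin{proof}[Proof of Theorem~\ref{amplificationtheorem}]
Choose a constant $n_0\geq6$ such that $5/n_0\leq\eta_0/k$ and such that the advantage assumption and Propositions~\ref{iterationproposition} and~\ref{propagationproposition} hold at every order $m\geq n_0$. On an input of order $n$, we construct predictors $\mathcal D_m$ for $n_0\leq m\leq n$, each with error at most $n^{-c-2}$ at order $m$. The predictor $\mathcal D_{n_0}$ computes the permanent directly.

Suppose that $\mathcal D_{m-1}$ has been constructed successfully. Every submatrix of $A_m$ of order $m-1$ is uniform. Expansion along a row therefore gives a reference predictor at order $m$ with error at most $1/n$. Run Proposition~\ref{propagationproposition} at order $m$ independently $n$ times. Except with probability $2^{-n}$, one of the resulting candidates has error at most $1/m$.

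Using $n^3$ uniform matrices, estimate the probability that each candidate disagrees with the reference predictor. Except with probability $2^{-\Omega(n)}$, all estimates are accurate to within $1/n$. The smallest estimate is then at most $3/m$, and a candidate attaining it has error at most $5/m\leq\eta_0/k$. Apply Proposition~\ref{iterationproposition}(b) to this candidate with $\eta=n^{-c-2}$ to obtain $\mathcal D_m$.

The predictor $\mathcal D_{m-1}$ is used only to select $\mathcal D_m$ and is never called by it. Hence all these predictors, and the whole construction, run in time polynomial in $n$. The construction is independent of the entries of the input and fails with probability $2^{-\Omega(n)}$. Running $\mathcal D_n$ on $A_n$ thus gives error at most $n^{-c-2}+2^{-\Omega(n)}\leq n^{-c}$ for large $n$.
\end{proof}

\end{document}
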